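# Shannon-Optimal Codes and the Distortion Region of Discrete Source Broadcast Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the transmission of a discrete memoryless source over a discrete memoryless broadcast channel when one receiver must attain its Shannon limit. For channels with positive transition probabilities, we show that a better channel can yield a smaller distortion if and only if the source and the channel satisfy a single-letter matching condition. Otherwise every optimal code is essentially digital. For degraded channels, the corresponding face of the distortion region then has a single-letter form. When the condition holds, no such form need exist. We construct one problem, with finite alphabets, two receivers and a physically degraded channel, in which an optimal distortion is a noncomputable number. Its distortion region has no finite-letter characterization with bounded auxiliary alphabets. Finally, for a binary source over a binary symmetric broadcast channel, we determine the weak-user endpoint of the region under bandwidth compression, and both endpoints under bandwidth expansion.

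## I. Introduction

By Shannon's separation theorem [1], a source code followed by a channel code attains the smallest possible distortion over a known channel. Such a code gains nothing when the channel turns out to be better than expected. Uncoded transmission does gain, and for suitably matched sources and channels it is also optimal [2], [3]. The source broadcast problem asks how far one code can serve several channels at once.

For the Gaussian case, hybrid digital-analog codes [4], [5] attain the Shannon limit of the weak receiver and give the strong receiver a smaller distortion, at every bandwidth ratio. Outer bounds were derived by Reznic *et al.* [6] and Tian *et al.* [7]. For general alphabets, Khezeli and Chen [8] obtained outer bounds by comparing broadcast channels. Yu, Li and Li [9] generalized these bounds, gave an inner bound based on the hybrid coding of Minero *et al.* [10], and proposed Coded Systematic Coding for the binary case. The known binary inner and outer bounds do not meet. Kochman *et al.* [11] showed that two binary receivers cannot both be optimal under bandwidth expansion, and noted that the method fails under compression.

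It is also natural to ask whether bounds of this kind can ever meet in general. Obstructions to computable characterizations are known for channels with memory [12] and for network coding [13]. They do not apply to a memoryless degraded broadcast channel, whose capacity region is classical.

In this paper, we prove a structure theorem for codes that attain the Shannon limit. Given the source sequence, almost every reconstruction symbol depends on each channel output either not at all or exactly as in a matched uncoded scheme. This has three consequences.

1. An optimal code can improve on a better channel exactly when a matching condition holds (Theorem 1).
2. In the matched case, choosing which source letter to send in which channel use can encode a very general optimization over permutations (Theorem 2). This leads to a single degraded two-user problem with no computable characterization (Theorem 3).
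3. In the binary case with bandwidth mismatch, an optimal weak receiver leaves no gain at all to the strong one. Under expansion, Coded Systematic Coding is optimal at the other endpoint (Theorem 4).

The structure theorem uses a junta theorem of Bourgain's type [14], which we derive from [15]. It also uses the device of revealing a random subset of the variables, as in [16]. Theorem 3 relies on the undecidability theorem of Bowen, Chapman, Lubotzky and Vidick [17], [18]. The idea of realizing a noncomputable number as a frequency under local rules comes from symbolic dynamics [19].

Section II sets up the problem and states two lemmas. Section III contains the main results, and Section IV concludes. The proofs are in the appendices.

## II. Problem Formulation and Preliminaries

### A. Notation

Alphabets and distortion values are finite, and logarithms are natural. We write $h$ for the binary entropy function and $p\star q=p(1-q)+q(1-p)$. The letter $c$ denotes positive constants that do not depend on the blocklength and may change from line to line. A real number is *computable* if an algorithm approximates it to any prescribed accuracy.

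### B. Problem Formulation

An encoder maps $m$ i.i.d. letters $S^m$ with law $p_S$ to the input $X^n$ of a memoryless broadcast channel $p_{Y_{[1:K]}|X}$. Receiver $k$ maps $Y_k^n$ to $\hat S_k^m$.

**Definition 1.** For a bandwidth mismatch factor $b$, the *distortion region* $\mathcal D$ is the set of $D_{[1:K]}$ for which some sequence of codes with $n/m\to b$ satisfies
$$\limsup \frac1m\sum_{j=1}^m\mathbb E\, d_k(S_j,\hat S_{k,j})\le D_k,\qquad 1\le k\le K .$$

The region is closed. Let $D_k^*$ be the point-to-point Shannon limit of receiver $k$. Write $W=p_{Y_1|X}$, let $C$ be its capacity, and let $R(\cdot)$ be the rate-distortion function for $d_1$.

**Definition 2.** Receiver 1 is *regular* if $p_S>0$, $W>0$, distinct inputs of $W$ have distinct output laws, and $0<bC<R(D_{\min})$, where $D_{\min}=\mathbb E\min_t d_1(S,t)$.

In that case $R(D_1^*)=bC$. By the optimality conditions for $R$ [20, Sec. 9.4], there are $\lambda>0$ and a positive function $\alpha$ such that
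$$R(D_1^*)=\mathbb E\log\alpha(S)-\lambda D_1^*, \tag{1}$$
and every optimal test channel has backward channel
$$Q_t(s)=p_S(s)\alpha(s)e^{-\lambda d_1(s,t)} \tag{2}$$
at each reconstruction symbol $t$ that it uses. Let $\mathcal T$ be the set of symbols used by some optimal test channel, where symbols with the same function $d_1(\cdot,t)$ are identified. Let $\mathcal X^*$ be the set of inputs used by some capacity-achieving law.

**Definition 3.** A *matched triple* consists of a pmf $\mu$ on $\mathcal S$, a nonconstant map $f:\mathcal S\to\mathcal X^*$ and a map $\gamma:\mathcal Y_1\to\mathcal T$ such that
$$\mu(s)W(y|f(s))=q(y)Q_{\gamma(y)}(s)\quad\text{for all }s,y, \tag{3}$$
where $q(y)=\sum_s\mu(s)W(y|f(s))$.

This is the distortion matching condition of Gastpar *et al.* [3], with an arbitrary law $\mu$ in place of $p_S$.

### C. Local Structure and Decodability Lemmas

In this subsection $p_S>0$, and $W>0$ has distinct rows. The family $\{Q_t\}_{t\in\mathcal T}$ may be any finite family of distinct positive pmfs, and $\mathcal X^*$ any set of inputs. A sequence of encoders and decoders $g=(g_j):\mathcal Y_1^n\to\mathcal T^m$ is *tight* if
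$$\Delta\triangleq\mathbb E\,D\Big(P_{S^m|Y_1^n}\Big\|\prod_jQ_{g_j(Y_1^n)}\Big)=o(n),\qquad \sum_i\mathbb P(X_i\notin\mathcal X^*)=o(n). \tag{4}$$

Let $s^m$ be encoded as $x^n$. A function $F:\mathcal Y_1^n\to\mathcal T$ is *admissible for* $(j,s^m)$ if it has the following property. Whenever all variables but one, say $y_i$, are fixed, the resulting function is either constant or the map $\gamma$ of a matched triple with $f(s_j)=x_i$.

**Lemma 1 (Local Structure).** For a tight sequence there are functions $\tilde g_{j,s^m}$, admissible for $(j,s^m)$, such that $\tilde S_j\triangleq\tilde g_{j,S^m}(Y_1^n)$ satisfies
$$\sum_j\mathbb P\big(g_j(Y_1^n)\ne\tilde S_j\big)=o(n).$$

**Lemma 2 (Decodability).** In Lemma 1, let $Y^{(1)},Y^{(2)},\dots$ be conditionally i.i.d. copies of $Y_1^n$ given $(S^m,\tilde S^m)$. Let $M$ be a function of $S^m$ with $H(M|Y^{(1)},\dots,Y^{(l)})\le\epsilon_l n$, where $\epsilon_l\to0$ as $l\to\infty$. Then $H(M|Y_1^n)=o(n)$.

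These lemmas are proved in Appendices A and B.

## III. Source Broadcast

### A. Discrete Memoryless Broadcast

The following theorem and its corollary are proved in Appendix C.

**Theorem 1.** If receiver 1 is regular, the following are equivalent.

(i) No matched triple exists.

(ii) Every sequence of codes attaining $D_1^*$ satisfies $H(X^n|Y_1^n)=o(n)$.

(iii) For a second receiver with $Y_2=X$ and $d_2=d_1$, $(D_1^*,D_2)\in\mathcal D$ implies $D_2\ge D_1^*$.

**Corollary 1.** Suppose receiver 1 is regular and has no matched triple. Suppose also that some capacity-achieving input law of $W$ gives $I(X;Y_k)\ge C$ for all $k$, as happens when receiver 1 is the weakest user of a degraded channel. Then $(D_1^*,D_2,\dots,D_K)\in\mathcal D$ if and only if there are a test channel $p_{\hat S_1|S}$ attaining $R(D_1^*)$ and functions $\hat s_k$ with
$$\mathbb E\,d_k\big(S,\hat s_k(\hat S_1)\big)\le D_k,\qquad 2\le k\le K.$$

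*Remark 1.* Matching is exceptional. By (2) and (3), it requires
$$\lambda\big[d_1(s,t')+d_1(s',t)-d_1(s,t)-d_1(s',t')\big]=\log\frac{W(y|x)W(y'|x')}{W(y'|x)W(y|x')}\ne0$$
for some symbols. For a given source and channel, this can hold for only finitely many slopes $\lambda$. At all other slopes, attaining the Shannon limit requires the receiver to decode the channel input, up to $o(n)$ bits.

### B. Discrete Memoryless Broadcast over Degraded Channel

We next show what can happen when matched triples exist. For $K=2$, define
$$D_2^\circ=\min\{D_2:(D_1^*,D_2)\in\mathcal D\}.$$
Let $\sigma_1,\dots,\sigma_k$ be permutations of a finite set, and let $w$ be a word in the $\sigma_a^{\pm1}$. We write $\operatorname{supp}w$ for the set of points moved by $w$, and $\operatorname{sp}(w)$ for the fraction of such points.

**Theorem 2.** Given nonempty words $w_1,\dots,w_R$ and nonzero rationals $\beta_1,\dots,\beta_R$, one can construct a rational $\beta_0$ and a two-user problem with $b=1$ such that
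$$D_2^\circ=\beta_0+\inf\sum_{r=1}^R\beta_r\operatorname{sp}(w_r). \tag{5}$$
The infimum is over all $k$-tuples of permutations of all finite sets. The source is uniform, and the channel is physically degraded with rational transition probabilities. The values of $d_2$ are rational, and those of $d_1$ are logarithms of rationals.

**Definition 4.** A *finite-letter characterization* of a region is a first-order formula without parameters that defines it in $(\mathbb R,+,\cdot,<,\exp)$.

For the problems of Theorem 2, this covers every description by finitely many inequalities, with rational coefficients, among entropies and expected distortions. Any fixed number of letters may be used. The auxiliary variables may be quantified existentially or universally, as in [8], [9], provided their alphabets have specified finite sizes.

**Theorem 3.** There is a single problem of the form in Theorem 2 for which:

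(a) $D_2^\circ$ is not computable;

(b) no algorithm lists the rational pairs outside $\mathcal D$;

(c) $\mathcal D$ has no finite-letter characterization.

Theorems 2 and 3 are proved in Appendices D and E.

*Remark 2.* By (b), no effective sequence of computable outer bounds converges to $\mathcal D$, even one designed for this problem alone. The cardinality bounds in Definition 4 are a natural requirement, since formulas with unrestricted auxiliary variables can describe the capacity regions of very general networks [21].

### C. Hamming Binary Broadcast

Let $S\sim\mathrm{Bern}(1/2)$ with Hamming distortion. Let receiver $k$ observe a binary symmetric channel (BSC) with crossover probability $p_k$, where $0\le p_2<p_1<1/2$. When $D_k^*>0$, it solves $\log2-h(D_k^*)=b(\log 2-h(p_k))$.

**Theorem 4.**

(a) If $b\ne1$ and $D_1^*>0$, then $(D_1^*,D_2)\in\mathcal D$ if and only if $D_2\ge D_1^*$.

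(b) If $b>1$ and $D_2^*>0$, then $(D_1,D_2^*)\in\mathcal D$ if and only if $D_1\ge D_2^*\star p_1$.

The proof is in Appendix F.

*Remark 3.* Part (a) shows that the single-user outer bound is not tight under compression, the case left open by the method of [11]. For the example $b=2$, $p_1=0.18$, $p_2=0.12$ of [9], the two endpoints are approximately $(0.068,0.068)$ and $(0.184,0.0068)$.

## IV. Concluding Remarks

For a regular receiver, a code at the Shannon limit can benefit from a better channel only through matched uncoded transmission. Without matching, this gives exact single-letter results. With matching, the optimal arrangement of the uncoded symbols can be noncomputable, so the degraded source broadcast problem has no general computable solution. We have not determined the binary region between its endpoints or its strong-user endpoint for $b<1$. Theorem 1 also leaves out channels with zero transition probabilities.

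## Appendix A: Proof of Lemma 1

In Appendices A–D, $S,X,Y$ denote the blocks $S^m,X^n,Y_1^n$ whenever a code is being analyzed, and subscripts $i,j$ index their letters. Put $\mathcal Y=\mathcal Y_1$, $\hat S=g(Y)$ and $w_0=\min W$.

Divergence from a product law is superadditive. Hence for every random variable $G$,
$$\sum_j\mathbb E\,D(P_{S_j|Y,G}\|Q_{\hat S_j})\le \mathbb E\,D\Big(P_{S|Y,G}\Big\|\prod_jQ_{\hat S_j}\Big)=\Delta+I(S;G|Y). \tag{6}$$

Let $U_t$ reveal each letter of $S$ independently with probability $t$. Let $U_t^j$ be $U_t$ with position $j$ hidden. The chain rule, applied in the order of i.i.d. uniform arrival times, gives
$$D(P\|P')=\int_0^1\sum_j\mathbb E_P\,D\big(P_{S_j|U_t^j}\|P'_{S_j|U^j_t}\big)\,dt \tag{7}$$
for any two laws of $S$. If $P'$ is a product law, each summand is nondecreasing in $t$, by convexity.

### A. A Junta Bound

Let $Y$ have independent coordinates, each taking every value with probability at least $w_0$. Obtain $Y'$ by resampling each coordinate with probability $\tau\in(0,1/2)$. Obtain $Y^J$ by resampling all coordinates outside a set $J$.

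We claim that there is $L=L(\tau)$, independent of $n$, such that every $F:\mathcal Y^n\to\mathcal T$ has a set $J$ with $|J|\le L$ and
$$\mathbb P\big(F(Y)\ne F(Y^J)\big)\le c\,\tau^{-1/2}\big[\mathbb P(F(Y)\ne F(Y'))+\tau\big]. \tag{8}$$
Here $c$ does not depend on $\tau$.

The left side equals $\sum_t\mathbb E\operatorname{Var}(1\{F=t\}|Y_J)$, which decreases as $J$ grows. So it suffices to treat $\{0,1\}$-valued $F$.

Let $F=\sum_AF_A$ be the orthogonal (Efron–Stein) decomposition. Call $F$ $(\ell,\eta)$-*flat* if $\sum_{A\ni i,|A|\le\ell}\mathbb EF_A^2\le\eta$ for all $i$. The Majority Is Stablest theorem for finite product spaces [15, Thm. 4.4] provides $\ell$ and $\eta\le\tau$, depending only on $\tau$ and $w_0$, such that every flat $F$ satisfies
$$\mathbb E\,F(Y)F(Y')\le\mathbb P(N\le z,\,N'\le z)+\tau .$$
Here $N,N'$ are standard normal with correlation $1-\tau$, and $\mathbb P(N\le z)=\mathbb EF$.

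For correlation $\cos\varphi$, the probability $\mathbb P(N\le z<N')$ is increasing and subadditive in $\varphi$ (cf. [22]). At $\varphi=\pi/2$ it equals $\operatorname{Var}F$. Hence every flat $F$ satisfies
$$\mathbb P(F(Y)\ne F(Y'))\ge c\sqrt\tau\operatorname{Var}F-2\tau. \tag{9}$$

We now use an energy increment, as in [23]. The quantity $\sum_A2^{-|A\setminus J|}\mathbb EF_A^2$ lies in $[0,1]$ and increases with $J$. It is the average, over the restrictions obtained by fixing $Y_J$, of the same quantity for the empty set.

Start from $J=\emptyset$. Suppose the restriction is not flat with probability more than $\eta$. Then add to $J$ one offending coordinate for each such value of $Y_J$. The energy grows by at least $2^{-\ell}\eta^2$, so the process ends with $|J|\le L$.

The average over restrictions of the left side of (9) is $2\sum_A(1-(1-\tau)^{|A\setminus J|})\mathbb EF_A^2$, which is at most its value for $F$. Averaging (9) over the flat restrictions proves (8).

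### B. Noise Stability of the Decoder

Return to the code. Obtain $Y'$ by passing each $X_i$ through the channel afresh with probability $\tau$, keeping $Y_i$ otherwise. Then $I(S;Y'|Y)\le\tau n\log|\mathcal Y|$, and $Y,Y'$ are exchangeable given $S$.

By (6) and Pinsker's inequality, $P_{S_j|Y,Y'}$ is close to both $Q_{g_j(Y)}$ and $Q_{g_j(Y')}$. In each case the expected squared $\ell_1$ distances sum to at most $c\tau n+o(n)$. Since the $Q_t$ are distinct,
$$\sum_j\mathbb P(g_j(Y)\ne g_j(Y'))\le c\tau n+o(n).$$
Apply (8) given $S=s$. This yields sets $J=J(j,s)$ of size at most $L$ with
$$\sum_j\mathbb P\big(g_j(Y)\ne g_j(Y^J)\big)\le c\sqrt\tau\,n+o(n). \tag{10}$$

### C. Dependence on One Output

Choose $\delta=\delta_n\to0$ with $\Delta/\delta=o(n)$, and put $U=U_{1-\delta}$. Define
$$a_j(y)=\mathbb E\big[D(P_{S_j|Y,U^j}\|Q_{g_j(y)})\mid Y=y\big],$$
$$b_i(y)=H(X_i|U,Y=y)+\mathbb P(X_i\notin\mathcal X^*|Y=y).$$
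By (7) and monotonicity, $\sum_j\mathbb Ea_j(Y)\le\Delta/\delta=o(n)$. Writing $Y_{\sim i}$ for all outputs but $Y_i$, we also have
$$\sum_iI(X_i;Y_i|Y_{\sim i},U)\le I(X;Y|U)\le H(S|U)=o(n).$$
The rows of $W$ are distinct, so only deterministic input laws give zero mutual information. By compactness and (4), $\sum_i\mathbb Eb_i(Y)=o(n)$. We can therefore choose $\epsilon=\epsilon_n\to0$ with
$$\sum_j\mathbb P(a_j(Y)>\epsilon)+\sum_i\mathbb P(b_i(Y)>\epsilon)=o(n). \tag{11}$$

The *$i$-line* through $y$ is the set of sequences that agree with $y$ outside position $i$. For $y'$ on this line,
$$w_0^2\le P(s|y')/P(s|y)\le w_0^{-2}. \tag{12}$$
Call $(i,j)$ a *link* at $y$ if $g_j$ is nonconstant on this line and $a_j\le\epsilon$ throughout it. A link at $Y$ is *valid* if the restriction of $g_j$ to the line is the map $\gamma$ of a matched triple with $f(S_j)=X_i$.

**Claim 1.** For large $n$, each $i$ belongs to at most $c$ links at any $y$.

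*Proof.* Fix $y'$ on the line, and apply (7) to $P_{S|y}$ and $P_{S|y'}$. By (12), the left side is at most $2\log(1/w_0)$. Suppose $(i,j)$ is a link with $g_j(y)\ne g_j(y')$. For $t\le1/2$, the two conditional laws of $S_j$ are within mean $\ell_1$ distance $c\sqrt\epsilon$ of two distinct $Q$'s, by (12) and Pinsker's inequality. So each such $j$ contributes at least a positive constant to (7). Summing over $y'$ proves the claim. ∎

**Claim 2.** The expected number of invalid links at $Y$ is $o(n)$.

*Proof.* By Claim 1 and (11), we may ignore links with $b_i(y)>\epsilon$. For any other link, let $\gamma$ be the restriction of $g_j$ to the line. Let $\nu$ be the law of $(S_j,X_i)$ given $Y=y$ and $U^j$. Replacing $y_i$ by $z$ changes $\nu$ to
$$\nu^z(s,x)\propto\nu(s,x)W(z|x)/W(y_i|x).$$
The continuous function
$$\psi(\nu)=\sum_zD(\nu_S^z\|Q_{\gamma(z)})+H_\nu(X_i|S_j)+\nu(X_i\notin\mathcal X^*)$$
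satisfies $\mathbb E[\psi(\nu)|Y=y]\le c\epsilon$, by (12).

If $\psi(\nu)=0$, then $\nu_S>0$ and $X_i=f(S_j)$ under $\nu$, for some $f:\mathcal S\to\mathcal X^*$. Then (3) holds with $\mu(s)\propto\nu_S(s)/W(y_i|f(s))$, and $f$ is nonconstant because $\gamma$ is. So the link is valid with $\nu$-probability one.

There are finitely many pairs $(\gamma,y_i)$. By compactness, for each $\eta>0$ there is $K_\eta$ with $\nu(\text{invalid})\le\eta+K_\eta\psi(\nu)$. Thus each of the at most $cn$ remaining links is invalid with conditional probability $o(1)$, uniformly. ∎

### D. Completion of the Proof

Fix $\tau$. Suppose $g_j$ violates the admissibility condition on the $i$-line through $Y$, for some $i\in J(j,S)$. Then either $a_j>\epsilon$ somewhere on that line, or $(i,j)$ is an invalid link. The expected number of such $j$ is therefore at most
$$Lw_0^{-1}\sum_j\mathbb P(a_j(Y)>\epsilon)+o(n)=o(n).$$

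Let $Y^0$ be an independent copy of $Y$ given $S$, and put $F_j(y)=g_j(y_J,Y^0_{J^c})$. Every value of $Y_J$ has conditional probability at least $w_0^L$. So the expected number of inadmissible $F_j$ is also $o(n)$.

Replace those functions by constants, and fix the best value of $Y^0$ for each $s$. By (10), the resulting admissible functions make at most $c\sqrt\tau n+o(n)$ errors on average. Letting $\tau\to0$ slowly proves the lemma. ∎

## Appendix B: Proof of Lemma 2

By Lemma 1 and Fano's inequality, $H(\hat S|\tilde S)+H(\tilde S|\hat S)=o(n)$. Since $I(S;Y|\hat S)\le\Delta$, it follows that $I(S;Y|\tilde S)=o(n)$. For fixed $l$, conditional independence gives
$$I(S;Y^{(1)},\dots,Y^{(l)}|\tilde S)\le l\,I(S;Y|\tilde S)=o(n).$$
Therefore $H(M|Y)\le H(\tilde S|Y)+H(M|\tilde S)\le\epsilon_ln+o(n)$. Now let $l\to\infty$. ∎

## Appendix C: Proof of Theorem 1 and Corollary 1

### A. Converse

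Consider codes attaining $D_1^*$. All inequalities in Shannon's converse are then asymptotically tight. So every limit point of the averaged law of $(S_j,\hat S_j)$ is given by an optimal test channel, and every limit point of the averaged input law achieves capacity.

After changing $o(n)$ reconstruction letters on average, we may assume that the decoder takes values in $\mathcal T^m$. By (1) and (2),
$$\Delta=I(S;Y)-mR(D_1^*)+\lambda\sum_j\big(\mathbb Ed_1(S_j,\hat S_j)-D_1^*\big)=o(n).$$
Thus the sequence is tight.

Under (i), admissible functions are constant, so $\tilde S$ is a function of $S$. The copies in Lemma 2 are then independent transmissions of $X$. From $l$ of them, each $X_i$ can be estimated with error probability tending to zero as $l\to\infty$. Fano's inequality and Lemma 2, with $M=X$, give (ii).

Assume (ii), and put $e_k(t)=\min_{\hat s}\sum_sQ_t(s)d_k(s,\hat s)$. By (6) with $G=X$, the law $P_{S_j|X}$ is close to $Q_{\hat S_j}$ on average. So even a receiver that knows $X$ has $d_k$-distortion at least $m^{-1}\sum_j\mathbb Ee_k(\hat S_j)-o(1)$.

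Passing to a limit point gives the necessity in Corollary 1. It also gives (iii), because a function of an optimal reconstruction carries at most $R(D_1^*)$ nats about the source letter.

### B. Achievability

Sufficiency in Corollary 1 follows from separate coding with one common message. It remains to show that (iii) fails when a matched triple $(\mu,f,\gamma)$ exists.

Let $I_0$ be the mutual information of the joint law (3). By convexity, there are an optimal reconstruction law $P^*$ that is positive on $\mathcal T$ and a capacity-achieving law $P_X^*$ that is positive on $\mathcal X^*$. For small $\epsilon>0$, define two single-letter auxiliary variables.

- $V=*$ with probability $\epsilon b$, and then $S\sim\mu$. For $t\in\mathcal T$, $V=t$ with probability $P^*(t)-\epsilon b\,q(\gamma^{-1}(t))$, and then $S\sim Q_t$.
- $V'=*$ with probability $\epsilon$, and then $X\sim\mu\circ f^{-1}$. For $x\in\mathcal X^*$, $V'=X=x$ with probability $P_X^*(x)-\epsilon\mu(f^{-1}(x))$.

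The marginals of $S$ and $X$ are $p_S$ and $P_X^*$, and
$$I(S;V)=R(D_1^*)-\epsilon bI_0=b\,I(V';Y_1).$$

Use a bandwidth factor slightly larger than $b$. Cover the source by a constant-composition $V$-codebook, and send the index with an independent random constant-composition $V'$-codebook. Apply $f$ to the starred source letters, and send the results in order in the starred channel positions. Fill the remaining starred positions with a fixed sequence whose type is close to $\mu\circ f^{-1}$.

By the covering, conditional typicality and packing lemmas [24], the index is decoded reliably. Receiver 1 outputs $V$ at unstarred positions and $\gamma(y)$ at starred ones, and attains $D_1^*$.

The noiseless receiver also knows $x=f(s)$ at the starred positions. There it outputs $\gamma(y_x)$, where $y_x$ maximizes $W(y|x)/q(y)$. By (2) and (3),
$$\lambda d_1(s,\gamma(y))=-\log\frac{W(y|f(s))}{q(y)}+(\text{a function of }s).$$
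Since $f$ is nonconstant, some row $W(\cdot|f(s))$ differs from $q$. So this receiver gains a fixed positive amount. Leaving a vanishing fraction of the source undescribed restores the factor $b$. ∎

## Appendix D: Proof of Theorem 2

### A. Construction

A source letter is a vector of independent uniform signs, called *atoms*. A channel input is a vector of signs whose coordinates, called *slots*, are grouped into *bundles* $0,1,\dots,k$. Each slot $u$ is assigned an atom $\alpha(u)$, as follows.

- Each bundle has one *pilot* slot, with an atom of its own.
- Each word $w_r$, of length $\ell$, has atoms $\alpha_0,\dots,\alpha_\ell$ of its own. Its $l$th letter, in order of application, has a *pair* of new slots, assigned $\alpha_{l-1}$ and $\alpha_l$. They lie in bundles $a$ and $0$, respectively, if the letter is $\sigma_a$. They lie in bundles $0$ and $a$ if it is $\sigma_a^{-1}$.
- One further *filler* bundle is not part of the channel. Each of its slots has an atom of its own.

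Let $\omega_u$ be half the logarithm of a prime, with different primes for different slots. The $\omega_u$ are linearly independent over $\mathbb Q$. Let $Z_u$ be independent signs with $\mathbb P(Z_u=-1)=p_u\triangleq1/(1+e^{2\omega_u})$.

Receiver 2 observes $X_uZ_u$ for every slot of the channel, the product $X_uX_{u'}$ for every pair, and $X_u$ for every pilot. Receiver 1 observes $(X_uZ_u)_u$, with each bundle independently replaced by zeros with probability $1/2$. The channel is physically degraded, and $W>0$ has distinct rows. Up to a factor depending only on $y$, $W(y|x)$ equals $\exp\sum_u\omega_uy_ux_u$.

We take enough filler slots that the sum of $\log2-h(p_u)$ over them is at least $C$.

A symbol $t\in\mathcal T$ assigns to each bundle, including the filler, either a sign vector or the zero vector. Put
$$Q_t(s)\propto\exp\sum_u\omega_ut_us_{\alpha(u)},\qquad d_1(s,t)=-\log Q_t(s).$$
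These pmfs are positive, rational and distinct. Under each of them the atoms are independent.

The distortion $d_2$ is a weighted sum of error indicators for the following *tasks*.

- Guess each pilot atom. The weight is a large integer $\Lambda$.
- If $\beta_r>0$, guess the product of the atoms $\alpha_0$ and $\alpha_\ell$ of $w_r$.
- If $\beta_r<0$, choose one of these two atoms and guess its value.

To fix the remaining weights, consider an *ideal routing* of $N$ letters by permutations $\pi_0,\dots,\pi_k$. At time $\pi_a(j)$, each slot $u$ of bundle $a$ carries atom $\alpha(u)$ of letter $j$. Put $\sigma_a=\pi_0^{-1}\pi_a$.

The observed products join atom $\alpha_0$ of letter $j$ to atom $\alpha_\ell$ of letter $w_r(j)$ through a *chain* of $\ell+1$ atoms. Receiver 2 knows each chain up to one sign. The posterior mean of that sign has modulus $\theta=|\tanh\sum_u\omega_uZ_u|$, where the sum is over the $2\ell$ slots of the chain. For each word, these moduli are i.i.d. over its chains, rational, nonconstant and less than one.

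The Bayes errors at letter $j$ are as follows, where $\theta'$ is an independent copy of $\theta$.

| Task | $w_r(j)=j$ | $w_r(j)\ne j$ |
|---|---|---|
| Product | $0$ | $(1-(\mathbb E\theta)^2)/2$ |
| Choice | $(1-\mathbb E\theta)/2$ | $(1-\mathbb E\max(\theta,\theta'))/2$ |

From left to right, the error strictly increases in the first row and strictly decreases in the second. So positive rational weights make the weighted difference equal to $\beta_r$. The pilots are known exactly. An ideal routing therefore has distortion
$$\beta_0+\sum_r\beta_r\operatorname{sp}(w_r), \tag{13}$$
where $\beta_0$ is rational and does not depend on $\Lambda$.

### B. Achievability

For every code, the total $d_1$-distortion equals $H(S|Y)+\Delta$. This is at least $n(H(p_S)-C)+\Delta$. We show that $H(p_S)-C$ is achievable together with (13). It then follows that $D_1^*=H(p_S)-C$, and that all codes attaining it are tight, with $\mathcal X^*=\mathcal X$.

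Fix an ideal routing, and let $NI_0$ be the information that it gives receiver 1 about the source. Multiply the routed input, coordinate by coordinate, by a uniform sign vector $V$. The input becomes uniform, which achieves capacity, so $I(V;Y_1^N)=N(C-I_0)$.

Over many such blocks, $V$ can therefore carry to both receivers a description of the filler atoms at any rate below $C-I_0$. Form this description by time-sharing between the zero symbol and the test channel $t_u=S_{\alpha(u)}Z_u$. It lowers the $d_1$-distortion by exactly its rate.

After $V$ is removed, the routed outputs give the true posterior of the other atoms. This lowers the $d_1$-distortion by a further $I_0$. Receiver 2 removes $V$ and attains (13).

### C. Structure of Optimal Codes

*Matched triples.* Taking logarithms in (3) gives
$$\log\mu(s)+\sum_u\omega_uy_uf_u(s)=\sum_u\omega_u\gamma_u(y)s_{\alpha(u)}+(\text{a function of }y).$$
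Changing the sign of one $y_u$ shows that $f_u$ is affine in the atoms. Since it takes values $\pm1$, it is either constant or a sign $\kappa_u$ times one atom.

Now subtract the identity at $y=0$, and compare the coefficients of each atom. By linear independence of the $\omega_u$, each slot satisfies one of two alternatives. Either $\gamma_u$ is constant, or
$$f_u(s)=\kappa_us_{\alpha(u)},\qquad \gamma_u(y)-\gamma_u(0)=\kappa_uy_u .$$
In the second case $\gamma_u(0)=0$, because $|\gamma_u|\le1$.

The coordinates of a bundle vanish together. So on each bundle, either $\gamma$ is constant, or $\gamma_u(y)=\kappa_uy_u$ and $f_u(s)=\kappa_us_{\alpha(u)}$ for all its slots. On the filler bundle, $\gamma$ is constant.

*Admissible functions.* Take codes attaining $D_1^*$ and apply Lemma 1. Fix $s$, $j$ and a bundle $a$. Let $z_i$ be the vector $(y_{i,u}x_{i,u}s_{j,\alpha(u)})_{u\in a}$. Component $a$ of $\tilde g_{j,s}$ is a function $F(z_1,\dots,z_n)$ whose one-variable restrictions are constant or the identity.

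Such a function is either constant or equal to one $z_i$. To see this, fix all variables but two, and suppose $F(z,v)=z$ for all $z$ at one value $v$. For $z\ne v$, the function $F(z,\cdot)$ is not the identity, so it is constantly $z$. The alphabet has at least three elements. So every $F(\cdot,v')$ is nonconstant, and hence is the identity. Changing the other variables one at a time proves the assertion.

When $F=z_i$, put $\pi_a(j)=i$. These partial maps depend only on $S$. Let $\mathcal B$ be the set of all pairs $(\pi_a(j),a)$, and let $M=(\mathcal B,X_{\mathcal B^c})$.

The copies in Lemma 2 coincide on the bundles in $\mathcal B$, and are independent transmissions on all other bundles. Many copies therefore reveal, with small error per bundle, whether a bundle is in $\mathcal B$ and, if it is not, its input. Hence
$$H(M|Y)=o(n). \tag{14}$$

*Recovering the routing.* Call a link $(i,j)$ an *$a$-link* if component $a$ of $g_j$ equals $(\kappa_uy_{i,u})_{u\in a}$ along its line, for some signs $\kappa_u$. Both the $a$-links and their signs are determined by $Y$. A valid $a$-link satisfies
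$$X_{i,u}=\kappa_uS_{j,\alpha(u)},\qquad u\in a. \tag{15}$$

For all but $o(n)$ of the pairs $(j,a)$ at which $\pi_a$ is defined, on average, $(\pi_a(j),j)$ is an $a$-link. Indeed, Lemma 1 and (11) extend from $Y$ to the whole $\pi_a(j)$-line at the cost of a factor $1/w_0$.

Suppose $(i,j)$ and $(i,j')$ are distinct $a$-links at $y$. If both are valid, (15) fixes the product of the pilot atoms of bundle $a$ in $S_j$ and $S_{j'}$. However,
$$\mathbb E\big[D(P_{S_j|Y,S_{j'}}\|Q_{g_j(y)})\mid Y=y\big]\le a_j(y)/(1-\delta)=o(1).$$
So one of the two links is invalid with conditional probability at least $c$. By Claim 2, the expected number of pairs $(i,a)$ with two $a$-links is $o(n)$.

Let $\mathcal B'$ consist of those $(i,a)\in\mathcal B$ such that $i$ has a unique preimage $j$ under $\pi_a$, and $(i,j)$ is valid and is the only $a$-link at $i$. Call the corresponding pairs $(j,a)$ *routed*. We have shown that $\mathbb E|\mathcal B\setminus\mathcal B'|=o(n)$.

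By (14) and Fano's inequality, $G=(\mathcal B',X_{(\mathcal B')^c})$ satisfies $H(G|Y)=o(n)$. Given $(Y,G)$, we have $X=\Phi(S)$ for a known map $\Phi$. This map is given by (15) on $\mathcal B'$ and is constant elsewhere.

### D. Converse

Let $\bar Y$ be the block observed by receiver 2, and give this receiver $(Y,G)$ as well. Define a reference posterior
$$\Gamma(s)\propto P\big(\bar Y\mid Y,X=\Phi(s)\big)\prod_jQ_{g_j(Y)}(s_j).$$
Since $G$ is a function of $(S,Y)$, the true posterior has the same form, with $P_{S|Y,G}$ in place of the product. The chain rule and (6) give
$$\mathbb E\,D(P_{S|\bar Y,Y,G}\|\Gamma)\le\Delta+H(G|Y)=o(n). \tag{16}$$

Choose permutations $\bar\pi_a$, depending only on $S$, that agree with $\pi_a$ at each $j$ that is the only preimage of $\pi_a(j)$. Then $\Gamma$ is a product over single atoms and over segments of the chains of $\bar\pi$.

Each task involves at most two of these factors, and each factor is involved in at most two tasks. So the tasks split into three classes, within each of which no factor is shared. Apply superadditivity and Pinsker's inequality to (16), one class at a time. The expected total distortion of receiver 2 is at least the expected sum of the weighted Bayes errors under $\Gamma$, minus $o(n)$.

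Suppose all pairs $(j,a)$ used by the chains of a word task are routed. Then on these chains $\Gamma$ is the posterior of the ideal routing $\bar\pi$, with the actual noise $Z$. The likelihood of an unerased slot comes from $Q$, and that of an erased slot comes from $\bar Y$. The conditional Bayes error is thus the ideal one, which is a function of $(\bar\pi,Z)$ alone.

Each unrouted pair affects word tasks of total weight at most $c$, where $c$ does not depend on $\Lambda$. On the other hand, its pilot atom does not enter $\Phi$. So that atom keeps its $Q$-marginal under $\Gamma$, and costs at least $\Lambda\min_up_u$. Choose $\Lambda\ge c/\min_up_u$.

The sum of the Bayes errors is then at least the corresponding sum for the ideal routing $\bar\pi$. Since $Z$ is independent of $\bar\pi$, the mean of this sum is $n$ times an average of values of (13). This proves (5). ∎

## Appendix E: Proof of Theorem 3

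### A. Tests

A *test* $\phi$ is a Boolean formula in statements $w(x)=x$, where each $w$ is a word. Let $v_\phi$ be the infimum, over tuples of permutations of finite sets, of the fraction of points $x$ at which $\phi$ is false. We use the following result.

**Theorem** ([17], [18]). *From a Turing machine one can compute a test $\phi$ and a rational $\delta>0$ such that $v_\phi=0$ if the machine halts, and $v_\phi\ge\delta$ otherwise.*

This is [18, Thm. 1.1] composed with the reduction from tailored games to subgroup tests in [17]. We take for $\phi$ the conjunction of all challenges of the subgroup test.

Three generators suffice. Given a test $\phi$ in $k$ generators, put $g_i=\sigma_2^{-i}\sigma_1\sigma_2^i$ for $1\le i\le k$, and $A=\operatorname{supp}\sigma_3$. The new test makes two requirements at $x$:

- $\sigma_2^ix\in A$ for some $1\le i\le k$;
- if $x\in A$, then $g_ix\in A$ for all $i$, and $\phi(g_1,\dots,g_k)$ holds at $x$.

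If $v_\phi=0$, the new test has value zero. Indeed, given permutations of $\Omega$, act on $\Omega\times\mathbb Z_k\times\mathbb Z_2$. Let $\sigma_2$ shift the middle coordinate, let $\sigma_1$ apply the $i$th permutation on layer $i$, and let $\sigma_3$ flip the last bit on layer $0$.

Conversely, suppose the new test fails on a fraction $\eta$ of a set $\Omega$. Then $|A|\ge(1-\eta)|\Omega|/k$. Each $g_i$ becomes a permutation of $A$ after at most $\eta|\Omega|$ changes. If the words of $\phi$ have total length $L$, this gives $v_\phi\le(1+L)k\eta/(1-\eta)$. So a computable gap remains.

We encode tests by strings over the nine-letter alphabet $\Sigma$ consisting of $\sigma_1^{\pm1},\sigma_2^{\pm1},\sigma_3^{\pm1}$ and the symbols "$=$", "$\ne$" and ";". A string is read while keeping a current word $w$, initially empty.

- A generator letter multiplies $w$ on the left.
- The symbol "$=$" or "$\ne$" adds the literal $w(x)=x$ or $w(x)\ne x$ to the current clause.
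- The symbol ";" closes the clause.

The string denotes the conjunction of its closed clauses. Every three-generator test is effectively equivalent to a string. Define
$$\vartheta=\sum_{\xi\in\Sigma^*}400^{-|\xi|-1}v_\xi .$$

Each $v_\xi$ can be approximated from above by exhaustive search, uniformly in $\xi$. If $\vartheta$ were computable, subtracting the other terms would also approximate each $v_\xi$ from below. That would decide the halting problem. So $\vartheta$ is not computable.

### B. One Rule That Runs All Tests

Consider a finite set $\Omega$ with permutations $\mathsf u,\mathsf q,\mathsf r,\mathsf h,\mathsf z,\sigma_1,\sigma_2,\sigma_3$. Each point has a label from a fixed finite set. A label is either blank or consists of:

- a kind, *program* or *timer*;
- an index in $\mathbb Z_{20}$ and a fail bit;
- flags *first* and *last*, a letter of $\Sigma$, and a state of a finite automaton.

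Identify $\Sigma$ with $\{1,\dots,9\}\subset\mathbb Z_{20}$. A *row* of length $\ell\ge0$ is a sequence $x_t=\mathsf u^tx_0$, $0\le t\le\ell$, of nonblank points with the same kind, index and fail bit. Only $x_0$ is flagged first, and only $x_\ell$ is flagged last. The *name* of a program row is the string of letters at $x_1,\dots,x_\ell$. Distinct rows are disjoint.

We impose the following requirements. All maps between rows are point by point, in order.

1. For every $x$, one of $x,\mathsf qx,\dots,\mathsf q^{19}x$ is a program row of length zero.
2. $\mathsf r$ maps each row onto a row with the same kind, length, name and fail bit, and with index larger by one.
3. $\mathsf h$ maps a program row with name $\xi$ and index $s\in\Sigma$ onto all but the last point of a program row named $\xi s$.
4. $\mathsf h$ maps a failed program row of index $0$ onto a timer row. It maps all but the last point of a timer row of index $0$ and positive length onto a timer row.
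5. Each $\sigma_i$ maps a program row onto a program row with the same name.
6. In a program row, $\mathsf zx_0=x_0$ and $\mathsf zx_t=\mathsf u\,g_t\,\mathsf zx_{t-1}$. Here $g_t$ is the letter at $x_t$ if that letter is a generator or an inverse, and the identity otherwise. The row is failed exactly when its name evaluates to false, where the statement $w(x)=x$ at position $t$ is read as $\mathsf zx_t=x_t$.

These requirements are local. A permutation maps a row onto a row if it commutes with $\mathsf u$ along the row and the image points have the proper labels. The evaluation in requirement 6 is checked through the automaton states.

So the requirements are enforced by one *rule*, imposed at every $x$. The rule is a Boolean formula in finitely many statements of the forms "$wx=x$" and "$wx$ has a given label". A row all of whose points obey the rule satisfies requirements 2–6, and we call it *sound*.

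Let $F$ be the number of points that violate the rule, and let $T_\ell$ be the number of timer rows of length $\ell$. We claim that
$$T_0\ge\vartheta|\Omega|-4F. \tag{17}$$

Take any class of $N$ rows specified by conditions on kind, length, name and fail bit. Start from its most frequent index and apply requirement 2 repeatedly. This shows that each index is carried by at least $N/20-F$ sound rows of the class.

Let $N_\xi$ be the number of program rows named $\xi$, and let $M_\xi$ be the number of failed ones. Requirements 1 and 3 give $N_\emptyset\ge(|\Omega|-F)/20$ and $N_{\xi s}\ge N_\xi/20-F$. Hence
$$N_\xi\ge20^{-|\xi|-1}|\Omega|-2F .$$

Extend the maps induced by the $\sigma_i$ on sound rows named $\xi$ to permutations of all rows named $\xi$. All but $(|\xi|+1)F$ starting rows meet only sound rows under the successive current words of $\xi$. For such a starting row, induction on $t$ shows that $\mathsf zx_t$ is the $t$th point of its image under the current word. So its fail bit is the true outcome of the test, and
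$$M_\xi\ge v_\xi N_\xi-(|\xi|+1)F .$$

Since $\mathsf h$ is injective, requirement 4 gives
$$T_\ell\ge\frac1{20}\Big(T_{\ell+1}+\sum_{|\xi|=\ell}M_\xi\Big)-2F. \tag{18}$$
Thus $T_0\ge\sum_\xi20^{-|\xi|-1}M_\xi-3F$. Since $\sum_\xi20^{-|\xi|-1}(|\xi|+3)<1$, this proves (17).

Conversely, there are structures with $F/|\Omega|\to0$ and $T_0/|\Omega|\to\vartheta$. Fix $\ell_0$ and take $|\Omega|$ sufficiently divisible. For each $|\xi|\le\ell_0$, create $20^{-|\xi|-1}|\Omega|$ program rows named $\xi$. Let the $\sigma_i$ act on them as copies of a nearly optimal triple for $\xi$. Define $\mathsf z$ and the fail bits by requirement 6.

Create timer rows in the numbers given by equality in (18) with $F=0$, and distribute the indices evenly in each class. The rows occupy less than half of $\Omega$, and the other points are blank. Choose the partial injections demanded by the requirements, and extend them to permutations. Violations occur only in program rows of length $\ell_0$, which occupy a vanishing fraction of $\Omega$ as $\ell_0\to\infty$.

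### C. Removing the Labels

For each word $w$ in the rule, add three items to the label of $x$: a claimed old label of $wx$, a claimed truth value of $wx=x$, and a colour in $\{1,2,3\}$. Impose the following conditions.

- The claims satisfy the rule, and the claimed labels are correct.
- A claim of $wx=x$ is true.
- A claim of $wx\ne x$ comes with different $w$-colours at $x$ and $wx$.

These conditions imply the rule. With honest claims and proper colourings of the cycles, they hold wherever the rule does. Together they say that finitely many pairs of sets are disjoint. Each set has the form $\operatorname{supp}w$ or $\{x:wx\text{ has label }\lambda\}$.

Introduce a generator $\tau_\lambda$ for each label $\lambda$, and represent the latter set by $\operatorname{supp}(w^{-1}\tau_\lambda w)$. Put
$$E(v,v')=\operatorname{sp}(v)+\operatorname{sp}(v')-\operatorname{sp}(vv').$$
The support of $vv'$ contains the symmetric difference of the two supports and lies in their union. So $E(v,v')$ is between one and two times the fraction of points in their intersection. Define
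$$\Pi=\sum_{\text{required pairs}}E(v,v')+2\sum_{\lambda<\lambda'}E(\tau_\lambda,\tau_{\lambda'})+1-\sum_\lambda\operatorname{sp}(\tau_\lambda).$$
Suppose $x$ lies in $k(x)$ of the sets $\operatorname{supp}\tau_\lambda$. The last three terms sum to at least the average of $(k(x)-1)^2$. So the fraction of points with $k(x)\ne1$ is at most $\Pi$.

Label the points by these supports, arbitrarily where $k(x)\ne1$. Then $F\le c\,\Pi|\Omega|$ for some integer $c$. Let $\mathcal L$ be the set of labels of timer rows of length zero. By (17),
$$\sum_{\lambda\in\mathcal L}\operatorname{sp}(\tau_\lambda)+(4c+1)\Pi\ge\vartheta. \tag{19}$$

In the other direction, take the structures built above, multiplied by $\mathbb Z_2$. Let $\tau_\lambda$ flip the new bit over the points labelled $\lambda$. Then $\Pi\to0$, and the left side of (19) tends to $\vartheta$.

The left side of (19) is an integer plus an integer combination of terms $\operatorname{sp}(w)$, and its infimum is $\vartheta$. Theorem 2 now gives (a).

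### D. Parts (b) and (c)

By (5), $D_2^\circ$ can be approximated from above. Since $\mathcal D$ is closed, a rational $t$ is less than $D_2^\circ$ exactly when $(D_1,t)\notin\mathcal D$ for some rational $D_1>D_1^*$. The number $D_1^*$ is computable. So a list as in (b) would approximate $D_2^\circ$ from below, contradicting (a).

A finite-letter characterization of $\mathcal D$ would make $D_2^\circ$ definable without parameters in the real exponential field. By Wilkie's model completeness and desingularization theorems [25], every such number is a coordinate of a nonsingular zero of a square system of exponential polynomials with integer coefficients. Newton's method, from a suitable rational starting point, computes that zero. This also contradicts (a). ∎

## Appendix F: Proof of Theorem 4

### A. The Weak-User Endpoint

Receiver 1 is regular. The two backward channels have log-likelihood ratios $\pm\log\frac{1-D_1^*}{D_1^*}$. A nonconstant $f$ produces posterior log-likelihood ratios $e\pm\log\frac{1-p_1}{p_1}$, where $e$ depends on $\mu$. So a matched triple requires $e=0$ and $D_1^*=p_1$, that is, $b=1$. Corollary 1 gives (a).

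### B. The Strong-User Endpoint

Coded Systematic Coding attains $(D_2^*\star p_1,D_2^*)$ for $b>1$ [9, Cor. 1, with $\theta=d_1=1/2$].

For the converse, write bits as signs, let $S,X$ denote blocks, and put $\theta_k=1-2p_k$. Let $Y^\theta$ be the output block of a BSC with correlation $\theta$ and input $X$. For a random vector $\xi$, put $\|\xi\|^2=m^{-1}\sum_j\mathbb E\xi_j^2$. We pass to subsequences freely.

*A partition.* For $\theta<\theta'\le\theta_1$, realize $Z=Y^{\theta'}$ and $Y=Y^\theta$ as a cascade $X\to Z\to Y$. Let $Z'$ be an independent copy of $Z$ given $(X,Y)$. Let $W'$ be the memoryless channel $X\to(Y,Z,Z')$, and let $W_2$ be the channel of receiver 2.

We choose a finite partition of $[0,\theta_1]$ such that, for consecutive points $\theta,\theta'$ and every single-letter input law $P$,
$$D(PW'\|P_0W')\le D(PW_2\|P_0W_2), \tag{20}$$
where $P_0$ is uniform.

Such a partition exists. Both sides of (20) vanish, with their first derivatives, at $P_0$. For a channel $V$, the second derivative in $P(1)$ is $\sum_y(V(y|1)-V(y|-1))^2/PV(y)$. For $W_2$, it exceeds that of any BSC with correlation at most $\theta_1$ by at least $4(\theta_2^2-\theta_1^2)$.

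For $W'$ with $\theta=0$, the second derivative tends to zero with $\theta'$. This handles the first interval. As $\theta/\theta'\to1$, it approaches that of the BSC with correlation $\theta'$ uniformly, because the likelihood ratios stay bounded and $Y=Z=Z'$ in each letter with probability tending to one. This handles the other intervals.

*Side information.* With $U_t$ as in Appendix A, let $\Psi_n(t)$ be the sum of $\|\mathbb E[S|Y^\theta,U_t]\|^2$ over the partition points $\theta$. It is bounded and nondecreasing in $t$. Along a subsequence it converges at every rational $t$. Choose $t_n\to0$ so slowly that $\Psi_n(t_n)\to\lim_{t\downarrow0}\lim_n\Psi_n(t)$, and put $G=U_{t_n}$.

Then $I(S;G)=o(n)$. For a fresh $U_\delta$ and each partition point $\theta$,
$$\lim_{\delta\downarrow0}\limsup_n\big\|\mathbb E[S|Y^\theta,G,U_\delta]-\mathbb E[S|Y^\theta,G]\big\|=0. \tag{21}$$

Put $\phi=\mathbb E[S|X,G]$ and $\psi_\theta=\mathbb E[S|Y^\theta,G]$. Clearly $\|\psi_0\|\to0$. Receiver 2 is regular and, as in part (a), has no matched triple. Theorem 1 and (6), applied to that receiver with side information $(X,G)$, give
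$$\|\phi\|\to1-2D_2^*. \tag{22}$$

*A Markov chain.* Fix consecutive points $\theta,\theta'$. Since the code attains $D_2^*$, the law of $Y^{\theta_2}$ given $G$ has mean divergence $o(n)$ from uniform. Replace $W_2$ by $W'$ one coordinate at a time, using (20) conditionally on the other outputs. This shows that
$$\mathbb E\,D\big(P_{Y,Z,Z'|G}\|(P_0W')^n\big)=o(n). \tag{23}$$

Holding $(Y,G)$ fixed, start from $(X,Z^{(0)})=(X,Z)$. Alternately resample $X$ given $Z$ and $Z$ given $X$. This produces a stationary chain $Z^{(0)},Z^{(1)},\dots$.

Fix $l$. By (23) and the chain rule, the law of $(Y,Z^{(0)},\dots,Z^{(l)})$ given $G$ has mean divergence $o(n)$ from the i.i.d. law arising from a uniform input. So the entropies of all subcollections of these blocks agree under the two laws, up to $o(n)$.

Under the i.i.d. law, each coordinate is, given $Y$, a two-state chain with one-step correlation
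$$\eta=1-\frac{1-\theta'^2}{1-\theta^2}.$$
Bounding mutual information by $\chi^2$-divergence, we get
$$I(S;Z^{(l)}|Y,G)\le I(Z^{(0)};Z^{(l)}|Y,G)\le n\eta^{2l}+o(n). \tag{24}$$

*A spectral bound.* Let $A$ be conditional expectation given $(Z,Y,G)$, acting on functions of $(X,Y,G)$. Let $U=(t,U_t)$ be fresh, with $t$ uniform on $[0,\delta]$. Put
$$\xi=\mathbb E\big[\,S-\mathbb E[S|Y,G,U]\;\big|\;X,Y,G\big].$$
The vector $A(A^*A)^l\xi$ has the same norm as $\mathbb E[\xi|Z^{(l)},Y,G]$. Jensen's and Pinsker's inequalities, followed by (7) and (24), give
$$\langle\xi,(A^*A)^{2l+1}\xi\rangle\le\frac2m\sum_jI(S_j;Z^{(l)}|Y,G,U)\le\frac{2\,I(S;Z^{(l)}|Y,G)}{\delta m}\le\frac{2b}{\delta}\eta^{2l}+o(1).$$
Hölder's inequality for the spectral measure of $A^*A$ yields
$$\|A\xi\|^{2(2l+1)}\le\|\xi\|^{4l}\big(2b\,\eta^{2l}/\delta+o(1)\big).$$
Letting $n\to\infty$ and then $l\to\infty$ gives $\|A\xi\|^2\le\eta\|\xi\|^2+o(1)$.

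By (21), letting $\delta\to0$ allows us to replace $\xi$ by $\phi-\psi_\theta$. Since $A(\phi-\psi_\theta)=\psi_{\theta'}-\psi_\theta$, orthogonality gives
$$\|\phi\|^2-\|\psi_{\theta'}\|^2\ge\frac{1-\theta'^2}{1-\theta^2}\big(\|\phi\|^2-\|\psi_\theta\|^2\big)-o(1).$$
Multiplying over the partition, we obtain $\|\psi_{\theta_1}\|\le\theta_1\|\phi\|+o(1)$.

Every decoder of receiver 1 satisfies $m^{-1}\sum_j\mathbb E[S_j\hat S_{1,j}]\le\|\psi_{\theta_1}\|$. With (22), this gives $1-2D_1\le(1-2p_1)(1-2D_2^*)$, which is $D_1\ge D_2^*\star p_1$. ∎

## References

[1] C. E. Shannon, "Coding theorems for a discrete source with a fidelity criterion," *IRE Nat. Conv. Rec.*, 1959.

[2] T. J. Goblick, "Theoretical limitations on the transmission of data from analog sources," *IEEE Trans. Inf. Theory*, vol. 11, 1965.

[3] M. Gastpar, B. Rimoldi, and M. Vetterli, "To code, or not to code: Lossy source-channel communication revisited," *IEEE Trans. Inf. Theory*, vol. 49, 2003.

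[4] U. Mittal and N. Phamdo, "Hybrid digital-analog (HDA) joint source-channel codes for broadcasting and robust communications," *IEEE Trans. Inf. Theory*, vol. 48, 2002.

[5] V. M. Prabhakaran, R. Puri, and K. Ramchandran, "Hybrid digital-analog codes for source-channel broadcast of Gaussian sources over Gaussian channels," *IEEE Trans. Inf. Theory*, vol. 57, 2011.

[6] Z. Reznic, M. Feder, and R. Zamir, "Distortion bounds for broadcasting with bandwidth expansion," *IEEE Trans. Inf. Theory*, vol. 52, 2006.

[7] C. Tian, S. Diggavi, and S. Shamai, "Approximate characterizations for the Gaussian source broadcast distortion region," *IEEE Trans. Inf. Theory*, vol. 57, 2011.

[8] K. Khezeli and J. Chen, "A source-channel separation theorem with application to the source broadcast problem," *IEEE Trans. Inf. Theory*, vol. 62, 2016.

[9] L. Yu, H. Li, and W. Li, "Distortion bounds for source broadcast problems," *IEEE Trans. Inf. Theory*, vol. 64, 2018; arXiv:1601.05661.

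[10] P. Minero, S. H. Lim, and Y.-H. Kim, "A unified approach to hybrid coding," *IEEE Trans. Inf. Theory*, vol. 61, 2015.

[11] Y. Kochman, O. Ordentlich, and Y. Polyanskiy, "A lower bound on the expected distortion of joint source-channel coding," arXiv:1902.07979.

[12] M. Agarwal, "Non-existence of certain kind of finite-letter mutual information characterization for a class of time-invariant Markoff channels," arXiv:1804.05977.

[13] C. T. Li, "Undecidability of network coding, conditional information inequalities, and conditional independence implication," arXiv:2205.11461.

[14] J. Bourgain, "On the distribution of the Fourier spectrum of Boolean functions," *Israel J. Math.*, vol. 131, 2002.

[15] E. Mossel, R. O'Donnell, and K. Oleszkiewicz, "Noise stability of functions with low influences: Invariance and optimality," *Ann. of Math.*, vol. 171, 2010.

[16] A. Montanari, "Estimating random variables from random sparse observations," *Eur. Trans. Telecommun.*, vol. 19, 2008.

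[17] L. Bowen, M. Chapman, A. Lubotzky, and T. Vidick, "The Aldous–Lyons conjecture I: Subgroup tests," arXiv:2408.00110.

[18] L. Bowen, M. Chapman, and T. Vidick, "The Aldous–Lyons conjecture II: Undecidability," arXiv:2501.00173.

[19] M. Hochman and T. Meyerovitch, "A characterization of the entropies of multidimensional shifts of finite type," *Ann. of Math.*, vol. 171, 2010.

[20] R. G. Gallager, *Information Theory and Reliable Communication*. Wiley, 1968.

[21] C. T. Li, "First-order theory of probabilistic independence and single-letter characterizations of capacity regions," arXiv:2108.07324.

[22] G. Kindler and R. O'Donnell, "Gaussian noise sensitivity and Fourier tails," in *Proc. IEEE Conf. Comput. Complexity*, 2012.

[23] C. Jones, "A noisy-influence regularity lemma for Boolean functions," arXiv:1610.06950.

[24] A. El Gamal and Y.-H. Kim, *Network Information Theory*. Cambridge Univ. Press, 2011.

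[25] A. J. Wilkie, "Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function," *J. Amer. Math. Soc.*, vol. 9, 1996.
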